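# Isospectral Tori in Loop Algebras and the Stability of Quasiperiodic Solutions of the Sine-Gordon Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The stability of the real quasiperiodic solutions of the sine-Gordon equation under finite energy perturbations on the line is determined for smooth spectral curves of every genus. If all branch points are real and a sign condition holds, every such perturbation, of any size, is given for all time by the unperturbed theta function formula with a modulated phase. An exact conservation law controls the modulation and yields nonlinear orbital stability. Every other solution in the family is linearly and nonlinearly unstable, with a growth rate computed from two Abelian integrals.

## 1. Introduction

The real finite-gap solutions of the sine-Gordon equation
$$u_{xx}-u_{tt}=\sin u \tag{1.1}$$
fill out tori in the Jacobi varieties of hyperelliptic curves **[C, EF]**. Harnad and Wisse **[HW]** derived them from Adler-Kostant-Symes (AKS) flows in the twisted loop algebra of $\mathfrak{su}(2)$. Their main result has the form $u=\mathcal U(\theta)$, where $\mathcal U$ is a logarithm of a quotient of theta functions and $\theta$ is linear in $x$ and $t$. The topological charge of these solutions was later found by Grinevich and Novikov **[GN]**, and a sharp amplitude bound by Wright **[W]**.

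Less is known about solutions that start near such a torus. In genus one, only the subluminal rotational waves are spectrally stable. This was stated by Scott **[S]** and proved in **[JMMP]**; see also **[DMS, UD]**. In genus two, Ercolani, Forest and McLaughlin **[EFM1]** found kink-kink trains to be stable at the level of the modulation equations, and breather and kink-radiation trains to be unstable. In **[EFM2]** they related instabilities of spatially periodic solutions to non-real double points of the spectrum. These works give neither a classification in arbitrary genus nor nonlinear stability on the line. For Hamiltonian periodic waves other than plane waves, the first result of the latter kind is the recent theorem of Bukieda and de Rijk **[BR]** on one-phase KdV waves.

We show here that the formula of **[HW]** extends from the torus to all finite energy perturbations, with uniform control of the phase, for one class of tori, and that all other tori are unstable. A torus will be said to be of *kink type* if its branch points are real and the constant $\rho$ of Section 2 is positive. In every genus $N\ge1$ the following holds.

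* If the torus is of kink type, each solution at finite $H^1\times L^2$ distance from one of its members equals $\mathcal U(\theta(x,t))$, and $\nabla\theta$ differs from its unperturbed value by a function bounded in $L^2(\mathbf R)$ for all time. For a small perturbation the bound is proportional to its size (Proposition 4.3).
* Otherwise, the linearized flow grows at an explicit exponential rate $\Lambda>0$, and arbitrarily small compactly supported perturbations move a fixed distance away from the whole torus (Propositions 3.1–3.3).

Two new ingredients are used. One is a rigidity property of Abelian integrals, by which a single non-real branch point forces instability. The other is a global system of Bäcklund coordinates on tori of kink type, in which the deviation of an arbitrary solution from the linear flow satisfies a Dirac system with a conserved norm.

Several of the tools are older. Real-normalized differentials and expansions in products of Baker-Akhiezer functions go back to Krichever **[Kr]**. The conservation law may be viewed as a multiphase form of Bogomolny's completion of the square **[B]**. Bäcklund transformations were used for the stability of localized waves in **[HoW]**, and Riccati equations for conserved quantities at low regularity in **[KV]**. The passage from linear to nonlinear instability follows the scheme of Guo and Strauss **[GS]**.

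## 2. Isospectral Tori for the Sine-Gordon Equation

Put $\xi=(x+t)/2$ and $\eta=(x-t)/2$, so that (1.1) reads $u_{\xi\eta}=\sin u$. Fix a monic real polynomial $R(E)$ of degree $2N$ with simple roots, positive on $[0,\infty)$, and a real number $\rho$ with $\rho^2=R(0)$. Let $\mathcal M$ be the set of matrices
$$L(\lambda)=\begin{pmatrix} i\lambda A(E)&B(E)\\-B^*(E)&-i\lambda A(E)\end{pmatrix},\qquad E=\lambda^2,\qquad \det L=EA^2+BB^*=R. \tag{2.1}$$
Here $A$ is a real polynomial of degree less than $N$, $B$ is a monic complex polynomial of degree $N$, and $B^*(E)=\overline{B(\bar E)}$. Up to a constant conjugation, these are the Lax matrices of **[HW**, (2.23)**]**. Since $R(0)\neq0$ and $R$ has no double root,
$$EA,\ B,\ B^*\ \text{ have no common zero.} \tag{2.2}$$
In particular $L(\lambda)$ never vanishes.

The set $\mathcal M$ is compact, because (2.1) bounds $A$ and $B$ on $[1,2]$. By (2.2), $B$ is prime to $B^*+sEA$ for generic $s\in\mathbf C$. Hence the complexified differential $2EA\,\delta A+B^*\delta B+B\,\delta B^*$ of the determinant maps onto the polynomials of degree less than $2N$, and $\mathcal M$ is an analytic manifold of dimension $N$.

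The AKS theorem **[A, HW]** shows that the vector fields
$$\partial_kL=[(\lambda^{1-2k}L)_+,L],\qquad k=1,\dots,N, \tag{2.3}$$
on $\mathcal M$ commute, where $+$ denotes the polynomial part. They are everywhere independent. Indeed, a traceless polynomial matrix commuting with the nowhere vanishing $L$ is a polynomial multiple of $L$, whereas the matrices $(\lambda^{1-2k}L)_+$ have distinct degrees less than $2N$. Each component $\mathbb T$ of $\mathcal M$ is therefore the quotient of $\mathbf R^N$ by a lattice, with the flow parameters $\theta$ as coordinates. We fix one component.

Define functions on $\mathbb T$ by
$$e^{iu}=B(0)/\rho,\qquad W_+=\text{the coefficient of }E^{N-1}\text{ in }A,\qquad W_-=A(0)/\rho. \tag{2.4}$$
Let $\xi,\eta$ be the parameters of the constant vector fields $a=\partial_N/2$ and $b=\partial_1/(2\rho)$. Written out, these flows are
$$A_\xi=\frac{B-B^*}{2i},\quad B_\xi=i(W_+B-EA),\quad A_\eta=\frac{e^{iu}B^*-e^{-iu}B}{2iE},\quad B_\eta=ie^{iu}A .$$
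The extreme coefficients give $u_\xi=W_+$, $u_\eta=W_-$ and $u_{\xi\eta}=\sin u$. If $\mathcal U:\mathbf R^N\to\mathbf R$ is a lift of $u$, we obtain the real analytic solutions
$$u_\theta(x,t)=\mathcal U(\theta+\xi a+\eta b) \tag{2.5}$$
of (1.1). This is the function expressed by theta functions in **[HW**, Proposition 3.2**]**. The two flows are $L_\xi=[U,L]$ and $L_\eta=[V,L]$, where
$$U=\frac12\begin{pmatrix}iu_\xi&\lambda\\-\lambda&-iu_\xi\end{pmatrix},\qquad V=-\frac1{2\lambda}\begin{pmatrix}0&e^{iu}\\-e^{-iu}&0\end{pmatrix}. \tag{2.6}$$

[*Remark.* The value of $R(0)$ is fixed in **[HW]**, which amounts to choosing a Lorentz frame. We leave it free. Changing the sign of $\rho$ interchanges $x$ and $t$ and adds $\pi$ to $u$.]

Let $\psi_\xi=U\psi$ and $\psi_\eta=V\psi$, and put $v=\psi_1\psi_2$, $\chi=\psi_2/\psi_1$. Direct differentiation gives
$$\frac{v_\xi}v=\frac\lambda2\Big(\chi-\frac1\chi\Big),\qquad \frac{v_\eta}v=\frac1{2\lambda}\Big(\frac{e^{-iu}}\chi-e^{iu}\chi\Big),\qquad v_{\xi\eta}=(\cos u)\,v. \tag{2.7}$$

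Let $\hat\Gamma$ be the compact curve $y^2=R(\lambda^2)$. A nonzero solution $\psi$ with $L\psi=iy\psi$ will be called a *Bloch solution* at $(\lambda,y)$. For such a solution
$$\chi=\frac{i(y-\lambda A)}B=\frac{iB^*}{y+\lambda A}. \tag{2.8}$$
The matrix $L-iy$, divided by $\lambda^{2N}$ near infinity, has rank one everywhere. Hence $\chi$ is a smooth map $\mathbb T\times\hat\Gamma\to\mathbf P^1$, holomorphic in the second variable. On the sheets where $y\sim\lambda^{2N}$ and $y\to\rho$, respectively,
$$\chi=i\big(1-W_+\lambda^{-1}+O(\lambda^{-2})\big)\ \ (\lambda\to\infty),\qquad \chi=ie^{-iu}\big(1-W_-\lambda+O(\lambda^2)\big)\ \ (\lambda\to0). \tag{2.9}$$

The involution $(\lambda,y)\mapsto(-\lambda,-y)$ has no fixed points and only changes the sign of $\psi_2$. Its quotient is the curve of genus $N$ used in **[HW]**,
$$\Gamma:\quad z^2=ER(E),\qquad z=\lambda y .$$
Write $\sigma(E,z)=(E,-z)$ and $\tau(E,z)=(\bar E,\bar z)$. The functions $k_\infty=z/E^N$ and $k_0=z/(\rho E)$ are inverse local parameters at $\infty$ and $0$. There are unique differentials
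$$\omega_+=\frac{E^N+c_{N-1}E^{N-1}+\dots+c_0}{2z}\,dE,\qquad \omega_-=\frac{\rho+c_1'E+\dots+c_N'E^N}{2Ez}\,dE \tag{2.10}$$
all of whose periods are real. Each has a single pole, which is double, with principal part $dk_\infty$ and $-dk_0$ respectively. Integrating from a root of $R$, set
$$h_\pm(P)=\operatorname{Im}\int^P\omega_\pm,\qquad h=\tfrac12(h_++h_-). \tag{2.11}$$

These functions are single valued and harmonic away from their poles. They are odd under $\sigma$. By uniqueness $\tau^*\omega_\pm=\bar\omega_\pm$, so they are also odd under $\tau$. Thus $h_\pm$ vanish at all fixed points of $\sigma$ and $\tau$ other than their own poles. Likewise $h_+-\operatorname{Im}k_\infty$ vanishes at $\infty$, and $h_-+\operatorname{Im}k_0$ vanishes at $0$.

A $\tau$-odd function harmonic at $\infty$ is $O(|\operatorname{Im}k_\infty^{-1}|)$ there, and similarly at $0$. Consequently, for real $\alpha\ne0$ and $\beta$,
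$$\begin{aligned}\operatorname{sgn}(\alpha h_++\beta h_-)&=\operatorname{sgn}(\alpha\operatorname{Im}k_\infty)&&\text{near }\infty,\\ \operatorname{sgn}(\beta h_++\alpha h_-)&=-\operatorname{sgn}(\alpha\operatorname{Im}k_0)&&\text{near }0.\end{aligned} \tag{2.12}$$

We need a uniform version of the usual growth estimate for Baker-Akhiezer functions.

**Proposition 2.1.** *There is a constant $C$, depending only on $\mathbb T$, such that every Bloch solution at a point over $P\in\Gamma\setminus\{0,\infty\}$ satisfies, for all $\xi,\eta$,*
$$\left|\log\frac{|\psi(\xi,\eta)|^2}{|\psi(0,0)|^2}+\xi h_+(P)+\eta h_-(P)\right|\le C. \tag{2.13}$$

*Proof.* Fix $\theta,\xi,\eta$, and let $F(P)$ be the expression between the bars. By (2.7) and (2.9), the logarithm of $v(\xi,\eta)/v(0,0)$ equals $i\xi k_\infty$ near $\infty$ and $-i\eta k_0$ near $0$, up to holomorphic functions vanishing at these points. Since $|\psi|^2=|v|(|\chi|+|\chi|^{-1})$, the function $F$ is smooth on all of $\Gamma$, and $F(\infty)=0$.

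Elsewhere $\psi$ can be chosen locally holomorphic in $P$. Hence $i\partial\bar\partial F$ is the difference of the pull-backs of the form $i\partial\bar\partial\log(1+|\chi|^2)$ on $\mathbf P^1$ at the points $\theta+\xi a+\eta b$ and $\theta$ of $\mathbb T$. By compactness of $\mathbb T\times\hat\Gamma$, the Laplacian of $F$ in a fixed conformal metric is bounded independently of $\theta,\xi,\eta$. The Green function of $\Gamma$ is integrable, so the oscillation of $F$ is uniformly bounded too. ∎

Distances from the torus will be measured locally, on translates of the triangle $\Delta=\{0\le t\le1-|x|\}$:
$$d(\tilde u;x,t)=\inf_{\theta\in\mathbf R^N,\ n\in\mathbf Z}\ \max_\Delta\big|\tilde u(x+\cdot,t+\cdot)-u_\theta-2\pi n\big|. \tag{2.14}$$

**Proposition 2.2.** *The map $\theta\mapsto e^{iu_\theta}|_\Delta$ is an embedding of $\mathbb T$ in $C(\Delta)$.*

*Proof.* For generic $\lambda$ we have $y\ne0$ and $h_+\neq0$. Let $\psi^\pm$ be Bloch solutions at $(\lambda,\pm y)$, and let $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. On $\eta=0$, the traceless solutions of $M_\xi=[U,M]$ are spanned by $L$ and $\psi^\pm(\psi^\pm)^TJ$. By (2.13), only the multiples of $L$ are bounded.

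If $e^{iu_\theta}=e^{iu_{\theta'}}$ on $\Delta$, this holds everywhere by analyticity. The two Lax matrices then solve the same equation, so $L'=c(\lambda)L$. Their determinants give $c^2=1$, and their leading coefficients give $c=1$.

Similarly, let $X$ be a constant vector field with $Xu_\theta=0$ on $\Delta$. Then $XL$ is a bounded solution, so $XL=c(\lambda)L$. Since $X\det L=0$, we get $c=0$ and $X=0$. ∎

## 3. Unstable Solutions of the Sine-Gordon Equation

Fix $u=u_{\theta_0}$. Let $S(t)$ be the evolution operator from time $0$ to time $t$, on $H^1(\mathbf R)\times L^2(\mathbf R)$, of the linearized equation
$$v_{tt}-v_{xx}+(\cos u)\,v=0. \tag{3.1}$$
By (2.13), a Bloch solution is bounded in $x$ exactly when $h(P)=0$. This leads us to define
$$\Lambda=\max\big\{|h_+(P)|\ :\ P\in\Gamma\setminus\{0,\infty\},\ h(P)=0\big\}. \tag{3.2}$$
The maximum exists because, by (2.12), the zeros of $h$ near $0$ and $\infty$ are fixed by $\tau$, so that $h_+$ vanishes at them.

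**Proposition 3.1.** *$\Lambda=0$ if and only if all roots of $R$ are real and $\rho>0$.*

*Proof.* Suppose that $\Lambda=0$ and that $R$ has a non-real root. The harmonic function $h$ vanishes there, and hence on an analytic arc $\gamma$ along which $E$ is not real. Since $\Lambda=0$, both $h_+$ and $h_-$ vanish on $\gamma$, so $\omega_\pm$ are real along $\gamma$. The meromorphic functions
$$F_1=\omega_-/\omega_+,\qquad F_2=dF_1/\omega_+$$
are therefore real on $\gamma$. Note that $F_1$ is not constant, as $\omega_\pm$ have different poles.

We claim that $F_1$ and $F_2$ generate the function field of $\Gamma$. The subfield they generate corresponds to a branched covering $\pi:\Gamma\to\Gamma'$, and $\omega_+=dF_1/F_2$ is the pull-back of a differential $\omega'$ on $\Gamma'$. At a point of ramification index $e$,
$$1+\operatorname{ord}\omega_+=e\,(1+\operatorname{ord}\omega').$$
At $\infty$ the left side is $-1$, so $e=1$ and $\omega'$ has a pole at $\pi(\infty)$. Any other point of that fibre would be another pole of $\omega_+$. Thus $\pi$ has degree one, as claimed.

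It follows that $(F_1,F_2)$ is injective outside a finite subset of $\Gamma$. But $F_j(\tau P)=\overline{F_j(P)}=F_j(P)$ on $\gamma$. Hence $\tau$ fixes all but finitely many points of $\gamma$, although $E$ is not real there. This contradiction shows that $\Lambda=0$ requires real roots.

Now let all the roots be real, and put $\Sigma=\{E\in\mathbf R:ER(E)\ge0\}$. Over the connected domain $\mathbf C\setminus\Sigma$, take the sheet $z=\sqrt E\sqrt R$ with $\operatorname{Im}\sqrt E>0$ and $\sqrt R\sim E^N$. Continuation along the positive axis gives $\sqrt{R}\,(0)=|\rho|$. On this sheet $h_\pm$ have boundary values zero, except that
$$h_+=\operatorname{Im}\sqrt E+o(1)\ \ (E\to\infty),\qquad (\operatorname{sgn}\rho)\,h_-=\frac{\operatorname{Im}\sqrt E}{|E|}+o(1)\ \ (E\to0).$$
The minimum principle gives
$$h_+>0,\qquad(\operatorname{sgn}\rho)\,h_->0\qquad\text{on this sheet.} \tag{3.3}$$

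If $\rho>0$, all zeros of $h$ lie over $\Sigma$, and $\Lambda=0$. If $\rho<0$, then $h\to+\infty$ as $E\to-\infty$ and $h\to-\infty$ as $E\to0^-$. So $h$ vanishes somewhere on the sheet, and $\Lambda>0$ by (3.3). ∎

Choose $P$ with $h(P)=0$ and $h_+(P)=-\Lambda$, and a Bloch solution $\psi$ over $P$. By (2.7), $v=\psi_1\psi_2$ solves (3.1), and $v_\xi=\lambda(\psi_2^2-\psi_1^2)/2$. Since $U$, $V$ and their derivatives are bounded, (2.13) yields, uniformly in $x$ and $t$,
$$|v|+|v_\xi|\asymp|\psi|^2\asymp e^{\Lambda t},\qquad|\partial^\alpha v|\le C_\alpha e^{\Lambda t}. \tag{3.4}$$

To see that nothing grows faster, we compute the Riemann function of (3.1). For space-time points $p,p'$, let $\Phi(\lambda;p,p')$ solve $\Phi_\xi=U\Phi$, $\Phi_\eta=V\Phi$ in $p$, with $\Phi=I$ at $p=p'$. The function $K=\Phi_{11}\Phi_{22}+\Phi_{12}\Phi_{21}$ is even in $\lambda$, hence holomorphic in $E\in\mathbf C^*$. It solves (3.1) in $p$, by polarization of (2.7). Put
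$$G(p,p')=\frac1{2\pi i}\oint K\,\frac{dE}E, \tag{3.5}$$
the integral being over any cycle with winding number one about $0$.

If $\eta=\eta'$, then $\Phi$ is entire in $\lambda$ and is diagonal with determinant one at $\lambda=0$. If $\xi=\xi'$, it is entire in $1/\lambda$ and equals $I$ at $\lambda=\infty$. In both cases $G=1$. Thus $G$ is the Riemann function, and the solution of (3.1) with right hand side $f$ and zero Cauchy data is
$$\frac12\int_0^t\int_{|x-x'|\le t-t'}G(p,p')f(p')\,dx'dt'. \tag{3.6}$$

**Proposition 3.2.** *For every $\nu>0$ there is a constant $C_\nu$ such that*
$$|G(p,p')|\le C_\nu e^{(\Lambda+\nu)(t-t')}\qquad\text{for }|x-x'|\le t-t'. \tag{3.7}$$
*Moreover, $\lim_{t\to\infty}t^{-1}\log\|S(t)\|=\Lambda$.*

*Proof.* In the cone write $\xi-\xi'=s(t-t')$ and $\eta-\eta'=-(1-s)(t-t')$, with $0\le s\le1$. Put $f_s=sh_+-(1-s)h_-$; then $|f_s|$ is a function of $E$. On a compact subset of $\mathbf C^*$ containing no root of $R$, the two eigenlines of $L$ are uniformly transversal, so (2.13) gives
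$$|K|\le Ce^{(t-t')|f_s|}.$$

It suffices to find, for each $s$, a cycle for (3.5) which avoids the roots and on which $|f_s|<\Lambda+\nu$. The same cycle then serves for nearby $s$, and finitely many cycles cover $[0,1]$. For $s=0$ take a large circle, and for $s=1$ a small one.

Let $0<s<1$. The product $f_sh$ is a continuous function of $E\in\mathbf C^*$. By (2.12), it is nonnegative on a large circle and nonpositive on a small circle. Let $Y$ be the part of the closed annulus between them where $|f_s|\ge\Lambda+\nu$. At a zero of $h$ we have $|f_s|=|h_+|\le\Lambda$, so $f_sh\ne0$ on $Y$. Hence
$$Y_+=(\text{outer circle})\cup\{E\in Y:f_sh>0\},\qquad Y_-=(\text{inner circle})\cup\{E\in Y:f_sh<0\}$$
are disjoint compact sets. Take a smooth function on the annulus equal to $\pm1$ on $Y_\pm$. A generic level set between these values avoids $Y$ and the roots, and is homologous to the inner circle. This proves (3.7).

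Given a solution $v$ of (3.1) with data of norm one, multiply it by a smooth function of $t$ equal to $0$ for $t\le0$ and to $1$ for $t\ge1$. The product solves (3.1) with a right hand side supported in $0\le t\le1$ and bounded in $L^2$. By (3.6) and (3.7), $\|v(t)\|_{L^2}\le Cte^{(\Lambda+\nu)t}$ for $t\geq1$. The energy inequality for $v_{tt}-v_{xx}+v=(1-\cos u)v$ gives a bound of the same form for $\|S(t)\|$.

Conversely, cut off the Cauchy data of the solution (3.4) between $|x|=t+1$ and $|x|=t+2$. The resulting data have norm $O(\sqrt t)$, and the solution at time $t$ is unchanged on $|x|\le1$. So $\|S(t)\|\ge ct^{-1/2}e^{\Lambda t}$ for $t\geq 1$. ∎

**Proposition 3.3.** *Suppose that $\mathbb T$ is not of kink type. There is $\varepsilon_0>0$ such that, for every $T\ge1$, equation (1.1) has a smooth real solution $\tilde u$ with*
$$d(\tilde u;0,T)\ge\varepsilon_0,$$
*whose Cauchy data differ from those of $u$ by compactly supported functions of norm at most $C_k\sqrt T\,e^{-\Lambda T}$ in each $H^k(\mathbf R)$.*

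*Proof.* By Proposition 3.1, $\Lambda>0$. Let $\mathcal T_\theta\subset C(\Delta)$ be the space of restrictions of the functions $Xu_\theta$, $X\in\mathbf R^N$. By Proposition 2.2 it has dimension $N$, so it varies continuously with $\theta$.

The functions $Xu_\theta$ and their derivatives are bounded on $\mathbf R^2$. By (3.4) and analyticity, the restriction to $\Delta$ of the growing solution $v$ for $u_\theta$ does not lie in $\mathcal T_\theta\otimes\mathbf C$. Normalize $|\psi(0,0)|=1$. The pairs $(\theta,\psi(0,0))$ then form a compact set. Hence there is $c_1>0$ such that $\operatorname{Re}v$ or $\operatorname{Im}v$ always has distance at least $c_1$ from $\mathcal T_\theta$.

Apply this at $\theta_T=\theta_0+T(a-b)/2$ and translate time by $T$. We obtain a real solution $v^T$ of (3.1) with
$$|\partial^\alpha v^T|\le C_\alpha e^{\Lambda(t-T)},\qquad \operatorname{dist}\big(v^T(\cdot,T+\cdot)|_\Delta,\ \mathcal T_{\theta_T}\big)\ge c_1 .$$
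Let $\tilde u=u+w$ solve (1.1), where $w$ has the Cauchy data of $\varepsilon v^T$, cut off between $|x|=T+1$ and $|x|=T+2$. For $\varepsilon\le1$ these data have the stated size.

The function $w$ solves (3.1) with a right hand side bounded by $w^2/2$. In the triangle $D=\{0\le t\le T+1-|x|\}$, let $M(t)$ be the maximum of $e^{\Lambda(T-t')}|w|$ over $t'\le t$. Using (3.6) and (3.7) with $\nu=\Lambda/2$, we find in $D$
$$|w-\varepsilon v^T|\le CM(t)^2\int_0^t(t-t')e^{3\Lambda(t-t')/2}e^{2\Lambda(t'-T)}dt'\le CM(t)^2e^{2\Lambda(t-T)}.$$
Thus $M\le C\varepsilon+CM^2$ and $M(0)\le C\varepsilon$, with $C$ independent of $T$. For small $\varepsilon$, continuity gives $M\le2C\varepsilon$. Therefore, on $\Delta$,
$$\tilde u(\cdot,T+\cdot)=u_{\theta_T}+\varepsilon v^T(\cdot,T+\cdot)+O(\varepsilon^2).$$

By Proposition 2.2 and Taylor's formula, any $u_\theta+2\pi n$ within $O(\varepsilon)$ of $u_{\theta_T}$ on $\Delta$ is within $O(\varepsilon^2)$ of $u_{\theta_T}+\mathcal T_{\theta_T}$. So $d(\tilde u;0,T)\ge c_1\varepsilon-C\varepsilon^2$. It remains to fix $\varepsilon$ sufficiently small. ∎

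## 4. Bäcklund Coordinates and Stable Solutions of the Sine-Gordon Equation

From now on $\mathbb T$ is of kink type, with roots $E_{2N}<\dots<E_1<0$. The $N+1$ intervals
$$I_0=[E_1,0],\qquad I_j=[E_{2j+1},E_{2j}]\quad(1\le j\le N-1),\qquad I_N=[-\infty,E_{2N}]$$
lift to disjoint analytic circles in $\Gamma$, which we call ovals. Over them $\lambda$ is imaginary and $y$ is real, so $|\chi|=1$ by (2.1) and (2.8).

For $1\le j\le N-1$, choose an interior point $-\kappa_j^2$ of $I_j$, with $\kappa_j>0$. Let $P_j$ be the point above it on the sheet (3.3), so that $h(P_j)>0$, and lift it to $\hat\Gamma$ by $\lambda=i\kappa_j$. Define angles $\varphi_j$ on $\mathbb T$ by
$$\chi(P_j)=ie^{i\varphi_j}. \tag{4.1}$$
The Riccati equations for $\chi$ that follow from (2.6) become
$$\partial_\xi\varphi_j=-u_\xi+\kappa_j\sin\varphi_j,\qquad\partial_\eta\varphi_j=\kappa_j^{-1}\sin(\varphi_j+u). \tag{4.2}$$
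This is the classical Bäcklund system. It is compatible for every solution $u$ of (1.1), whether finite-gap or not.

**Proposition 4.1.** *The map $\Pi=(u,\varphi_1,\dots,\varphi_{N-1})$ is a diffeomorphism of $\mathbb T$ onto $(\mathbf R/2\pi\mathbf Z)^N$. In these coordinates, the vector fields*
$$X_+=\frac\partial{\partial u}-\sum_j\frac\partial{\partial\varphi_j},\qquad X_-=\frac\partial{\partial u}$$
*satisfy*
$$X_-W_+=c\,X_+W_-,\qquad c=\rho\prod_{j=1}^{N-1}\kappa_j^{-2}>0. \tag{4.3}$$

*Proof.* We have $B\chi^2+2i\lambda A\chi+B^*=0$, and $\lambda,\chi$ determine $y$. So $\chi$ has degree at most $2N$ on $\hat\Gamma$. For a tangent vector $X$ to $\mathbb T$, (2.8) gives
$$g_X:=-i\,\frac{X\chi}\chi=i\,\frac{(z+EA)\,XA+B^*XB}{BB^*}. \tag{4.4}$$
The pole divisor of $g_X$ is bounded by the sum of the zero and pole divisors of $\chi$. Hence $g_X$ has degree at most $4N$ on $\hat\Gamma$, and at most $2N$ on $\Gamma$. It is real and finite on the ovals, and by (2.9) and (4.1)
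$$g_X(\infty)=0,\qquad g_X(0)=-Xu,\qquad g_X(P_j)=X\varphi_j .$$

If $d\Pi(X)=0$, then $g_X$ vanishes on every oval. A nonzero real analytic function on a circle has an even number of zeros, counted with multiplicity. So $g_X$ has at least $2N+2$ zeros and vanishes identically. By (4.4), $XA=XB=0$. Thus $\Pi$ is a local diffeomorphism.

Next suppose $\Pi(\theta)=\Pi(\theta')$. The quotient $\chi/\chi'$ of the corresponding functions is meromorphic on $\Gamma$, of degree at most $2N$. On each oval it has modulus one, and it has winding number zero because $\mathbb T$ is connected. It equals $1$ at a point of each oval. Applying the same count to its argument, we find that it takes the value $1$ at least $2N+2$ times. Hence $\chi=\chi'$ and $L=L'$. So $\Pi$ is injective, and therefore a diffeomorphism of tori.

To prove (4.3), put
$$(\alpha_-,\beta_-)=(X_-A,\ X_-B),\qquad(\alpha_+,\beta_+)=(X_+A,\ X_+B-iB).$$
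Both pairs satisfy $2EA\alpha+B^*\beta+B\beta^*=0$. The cross product of the two vectors $(\alpha_\pm,\beta_\pm,\beta_\pm^*)$ is therefore a multiple $q\cdot(2EA,B^*,B)$, and $q$ is a polynomial by (2.2). In particular
$$\alpha_+\beta_--\alpha_-\beta_+=qB. \tag{4.5}$$

Only $\beta_+$ has degree $N$, with leading coefficient $-i$. So $\deg q\le N-1$, and the coefficient of $E^{N-1}$ in $q$ is $iX_-W_+$. Since $X_-\varphi_j=0$ and $X_+\varphi_j=-1$, (4.4) shows that $(z+EA)\alpha_\pm+B^*\beta_\pm=0$ at $P_j$. There $|B|^2=R+\kappa_j^2A^2>0$, so $q(-\kappa_j^2)=0$. Hence
$$q=i(X_-W_+)\prod_{j=1}^{N-1}(E+\kappa_j^2).$$
Finally, $X_\pm u=1$ gives $\beta_-(0)=iB(0)$ and $\beta_+(0)=0$. By (4.5), $q(0)=i\alpha_+(0)=i\rho X_+W_-$. Comparing the two values of $q(0)$ proves (4.3). ∎

We lift $\Pi$ to a diffeomorphism of $\mathbf R^N$ with first component $\mathcal U$. Its derivatives and those of its inverse are bounded. These coordinates allow us to assign a phase to an arbitrary solution $\tilde u$ of (1.1).

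Solutions are understood to have $(\tilde u,\tilde u_t)$ continuous in $t$ with values in $H^1_{loc}\times L^2_{loc}$. The Cauchy problem is globally well posed in this class, since the nonlinearity is Lipschitz and the speed of propagation is finite. On $t=0$, the system (4.2) for $\tilde u$ reduces to
$$2\,\partial_x\tilde\varphi_j=-\tilde u_x-\tilde u_t+\kappa_j\sin\tilde\varphi_j+\kappa_j^{-1}\sin(\tilde\varphi_j+\tilde u). \tag{4.6}$$

**Proposition 4.2.** *Let $\tilde u$ solve (1.1), and let $\tilde\varphi_j$ solve (4.6) at $t=0$. There is a continuous map $\theta:\mathbf R^2\to\mathbf R^N$, equal to $\Pi^{-1}(\tilde u,\tilde\varphi)$ at $t=0$, such that*
$$\tilde u=\mathcal U(\theta),\qquad\theta_\xi=a+r_+X_+(\theta),\qquad\theta_\eta=b+r_-X_-(\theta), \tag{4.7}$$
*where $r_+=\tilde u_\xi-W_+(\theta)$ and $r_-=\tilde u_\eta-W_-(\theta)$. The quantity*
$$Q=\int_{\mathbf R}(r_+^2+c\,r_-^2)\,dx\in[0,\infty] \tag{4.8}$$
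*does not depend on $t$.*

*Proof.* First let $\tilde u$ be smooth. Extend $\tilde\varphi_j$ to the plane by the compatible system (4.2), and put $\theta=\Pi^{-1}(\tilde u,\tilde\varphi)$. On the torus itself, (4.2) says that
$$d\Pi(a)=(W_+,\ -W_++\kappa_j\sin\varphi_j),\qquad d\Pi(b)=(W_-,\ \kappa_j^{-1}\sin(\varphi_j+u)).$$
Subtracting these from the derivatives of $(\tilde u,\tilde\varphi)$ gives (4.7).

The derivatives of $W_+$ along $b$ and of $W_-$ along $a$ both equal $\sin\mathcal U$, and $\tilde u_{\xi\eta}=\sin\mathcal U(\theta)$. With $\mu=(X_+W_-)(\theta)$, equations (4.7) and (4.3) therefore give the Dirac system
$$\partial_\eta r_+=-c\mu\,r_-,\qquad\partial_\xi r_-=-\mu\,r_+. \tag{4.9}$$
Hence $\partial_\eta(r_+^2)=c\,\partial_\xi(r_-^2)$, that is,
$$\partial_t(r_+^2+cr_-^2)=\partial_x(r_+^2-cr_-^2). \tag{4.10}$$
As $c>0$, the density dominates the flux. Integrating over a trapezoid, we find for all $t,t'$ and $\ell>0$
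$$\int_{|x|\le\ell}(r_+^2+cr_-^2)(x,t)\,dx\le\int_{|x|\le\ell+|t-t'|}(r_+^2+cr_-^2)(x,t')\,dx. \tag{4.11}$$

For general $\tilde u$, approximate the Cauchy data by smooth data, keeping $\tilde\varphi_j(0)$ fixed. By Gronwall's inequality, the solutions of (4.6) converge locally uniformly. By (4.7), the first derivatives of the approximating phases are bounded in $L^2_{loc}(dx)$, locally uniformly in $t$. The phases are thus equicontinuous, and a subsequence converges locally uniformly. Along it $r_\pm$ converge in $L^2_{loc}$ at each time, so (4.7) and (4.11) pass to the limit. Now let $\ell\to\infty$ in (4.11) and interchange $t$ and $t'$. ∎

It remains to choose the solutions of (4.6) so that $Q$ is finite.

**Proposition 4.3.** *Let $\mathbb T$ be of kink type and $u=u_{\theta_0}$. Let $\tilde u$ be any solution of (1.1) with*
$$\delta:=\|(\tilde u-u,\ \tilde u_t-u_t)|_{t=0}\|_{H^1\times L^2}<\infty .$$
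*Then there is a continuous map $\vartheta:\mathbf R^2\to\mathbf R^N$ such that*
$$\tilde u(x,t)=\mathcal U\big(\theta_0+\xi a+\eta b+\vartheta(x,t)\big),\qquad\sup_{t\in\mathbf R}\big(\|\vartheta_x\|_{L^2}+\|\vartheta_t\|_{L^2}\big)<\infty. \tag{4.12}$$
*There are constants $\delta_0,C>0$, depending only on $\mathbb T$, such that for $\delta\le\delta_0$ the map $\vartheta$ can be chosen so that, for all $x$ and $t$,*
$$\|\vartheta_x(t)\|_{L^2}+\|\vartheta_t(t)\|_{L^2}\le C\delta,\qquad d(\tilde u;x,t)\le C\delta, \tag{4.13}$$
$$\|(\tilde u-u,\ \tilde u_t-u_t)(t)\|_{H^1\times L^2}\le C(1+|t|)\,\delta. \tag{4.14}$$
*Moreover, $\|S(t)\|\le C(1+|t|)$.*

*Proof.* *Small perturbations.* Fix the $\kappa_j$, work at $t=0$, and omit the index $j$. Let $\varphi$ be the angle (4.1) along $u$, and put
$$m=\tfrac12\big(\kappa\cos\varphi+\kappa^{-1}\cos(\varphi+u)\big).$$
For the Bloch solution over $P_j$ we have $|\psi|^2=2|v|$, and (2.7) gives $\partial_x\log|\psi|^2=-m$. By Proposition 2.1,
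$$\int_x^{x'}m=h(P_j)(x'-x)+O(1).$$
Since $h(P_j)\ne0$, the operator $\partial_x-m:H^1\to L^2$ has a bounded inverse, given by an exponentially decaying kernel.

For $\tilde\varphi=\varphi+f$, equation (4.6) takes the form $f_x-mf=n(f)$. The embedding $H^1\subset L^\infty$ gives, for $\delta\le1$ and $f,f'$ in the unit ball of $H^1$,
$$\|n(f)\|_{L^2}\le C\big(\delta+\|f\|_{H^1}^2\big),$$
$$\|n(f)-n(f')\|_{L^2}\le C\big(\delta+\|f\|_{H^1}+\|f'\|_{H^1}\big)\|f-f'\|_{H^1}.$$
For small $\delta$, the contraction principle yields a solution with $\|f\|_{H^1}\le C\delta$.

Apply Proposition 4.2 and set $\vartheta=\theta-\theta_0-\xi a-\eta b$. Then $\|\vartheta(0)\|_{H^1}\le C\delta$. Since $W_\pm$ are Lipschitz, $Q\le C\delta^2$. Conservation of $Q$ and (4.7) give the first bound in (4.13).

On a translate of $\Delta$, this bound controls both the oscillation of $\vartheta$ in $x$ and the change in time of its mean over the base interval. So $\vartheta$ oscillates by at most $C\delta$ there, which gives the second bound. Integration in time gives $\|\vartheta(t)\|_{L^2}\le C(1+|t|)\delta$, and (4.14) follows because the derivatives of $\mathcal U$ are bounded. The bound on $S(t)$ is obtained by scaling a fixed smooth compactly supported perturbation to zero in (4.14).

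*Perturbations of any size.* Now the $\kappa_j$ are chosen according to the data. Let $Z(\lambda)=(U+V)/2$ at $t=0$, and let $\tilde Z(\lambda)$ be the same matrix for $\tilde u$. Consider the connected domain $\operatorname{Im}\lambda>0$, $\lambda^2\notin\Sigma$.

There, by (2.13) and (3.3), the two Bloch solutions give an exponential dichotomy, so $\partial_x-Z:H^1\to L^2$ is invertible. Multiplication by $\tilde Z-Z\in L^2$ is compact from $H^1$ to $L^2$. For $\lambda=i\kappa$ with $\kappa$ large, $\tilde Z-i\kappa J/4$ is bounded in $L^2+L^\infty$. The inverse of $\partial_x-i\kappa J/4$ has norm $O(\kappa^{-1})$ on $L^2$, and norm $O(\kappa^{-1/2})$ from $L^2$ to $L^\infty$. So $\partial_x-\tilde Z$ is invertible for such $\lambda$. By the analytic Fredholm theorem it is invertible outside a discrete set, and we choose the points $i\kappa_j$ outside that set.

Fix $j$. On $|x|\ge x_0$, with $x_0$ large, the perturbation coincides with a small one. Apply the contraction argument at both $P_j$ and $\sigma P_j$. On each of the two half-lines we obtain solutions $\tilde\varphi^+$ and $\tilde\varphi^-$ of (4.6), which differ from the respective unperturbed angles by $H^1$ functions. The corresponding solutions $\tilde\psi^\pm$ of $\psi_x=\tilde Z\psi$ are proportional to $(1,ie^{i\tilde\varphi^\pm})$. The coefficient $m$ changes only by an $L^2$ function, so
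$$|\tilde\psi^\pm|^2=\exp\big(\mp h(P_j)x+o(|x|)\big).$$

Continue $\tilde\varphi^+$ and $\tilde\psi^+$ from the right half-line to all of $\mathbf R$, and call the results $\tilde\varphi_j$ and $\tilde\psi$. On the left half-line $\tilde\psi=\alpha\tilde\psi^++\beta\tilde\psi^-$. Here $\alpha\ne0$, since otherwise $\tilde\psi$ would lie in the kernel of $\partial_x-\tilde Z$ in $H^1$. Hence $\tilde\varphi_j-\tilde\varphi^+$ tends exponentially to a multiple of $2\pi$ as $x\to-\infty$.

Thus $e^{i\tilde\varphi_j}-e^{i\varphi_j}\in L^2(\mathbf R)$ for every $j$. By Proposition 4.1, $W_\pm$ are smooth $2\pi$-periodic functions of $(u,\varphi)$. So $Q<\infty$ at $t=0$, and (4.12) follows from Proposition 4.2. ∎

[*Remark.* For $N=1$ we have $u_\xi=\rho u_\eta$ and $R=E^2+(u_\xi^2+2\rho\cos u)E+\rho^2$. The wave is subluminal exactly when $\rho>0$, and rotational exactly when the roots are real. The criterion thus reduces to that of **[S, JMMP]**.]

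## Conclusions

Propositions 3.1–3.3 and 4.3 show that, for a real isospectral torus with smooth spectral curve of any genus, the following are equivalent:

1. All branch points are real and $\rho>0$.
2. The linearized flow grows subexponentially on $H^1\times L^2$.
3. The linearized flow grows at most linearly on $H^1\times L^2$.
4. Small $H^1\times L^2$ perturbations stay uniformly close to the torus, in the distance (2.14), for all time.

The criterion and the rate $\Lambda$ depend only on $R$ and $\rho$. They are the same on all components of $\mathcal M$, although the topological charge is not **[GN]**. In particular, lattices that mix kinks and antikinks are as stable as lattices of kinks alone. In the stable case the theta function formula of **[HW]** represents every finite energy perturbation exactly, with the linear motion of the phase replaced by (4.7) and (4.9). Singular spectral curves and the asymptotic behaviour of $\vartheta$ as $t\to\infty$ have not been treated here.
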